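# Termination of Linear-Constraint Loops from a Given State Is Undecidable

Claude

*Autonomous unpublished manuscript*

## Abstract

A linear-constraint loop repeats one conjunction of rational linear inequalities between the current and the next values of its variables. We prove that it is undecidable whether such a loop terminates from a given initial state. This holds for one fixed loop with four variables over the reals or the rationals, and with five variables over the integers. The best previous lower bounds were hardness for the Positivity Problem and, over the integers, EXPSPACE-hardness (Ben-Amram, Genaim and Masud, TOPLAS 2012).

As consequences, we obtain the undecidability of distributional safety in Markov decision processes, and of membership in the maximal controlled invariant set of a constrained linear system. The proof takes the convex hull of a lifted branching program. Quadratic inductive invariants with positivstellensatz certificates show that the hull has no spurious infinite run.

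## 1 Introduction

**Linear-Constraint Loops.** A *single-path linear-constraint loop* has the form

$$\textbf{while } (Gx\le g)\ \textbf{ do }\ Ax+A'x'\le b,$$

where $x$ and $x'$ are the values of the variables before and after an iteration. The successor $x'$ is chosen non-deterministically, and the body has no branching. These loops are a basic model of termination analysis; see the survey [5].

**Termination from a Given State.** We ask whether all runs from a given initial state are finite. For deterministic affine updates, this question contains the Positivity Problem for linear recurrence sequences, which is a long-standing open problem [21]. For general loops over the integers, Ben-Amram, Genaim and Masud [4] proved EXPSPACE-hardness with a precondition and left decidability open. To our knowledge, it has remained open over $\mathbb Z$, $\mathbb Q$ and $\mathbb R$.

**Convexity.** The difficulty is that the transition relation is convex. A loop that allows two instructions also allows every mixture of them. This appears to rule out the conditional jumps on which undecidability proofs depend.

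**Motivation.** The same question arises in two other fields.

- *Markov decision processes (MDPs).* Distributional safety asks for a strategy that keeps the distribution over states inside a polytope at all times. For a given initial distribution, the problem was known to be Skolem-hard, and its decidability was open [1, 2].
- *Control.* The states from which a linear system can respect polyhedral constraints forever form its maximal controlled invariant set [6]. The standard iteration for computing this set need not stop, and no exact membership test was known.

**Our Contribution.** We prove the following results.

- *Simulation.* Every Turing machine is simulated by a loop with four real variables (Lemma 1 and Theorem 1).
- *Undecidability.* Termination from a given state is undecidable for a fixed loop over $\mathbb R$, $\mathbb Q$ and $\mathbb Z$ (Theorem 2). Reachability is undecidable over $\mathbb R$ and $\mathbb Q$ (Theorem 3).
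- *Applications.* Both problems above are undecidable (Theorems 4 and 5). For MDPs, it is even undecidable whether some strategy keeps the probability of a given set of states at least $1/2$ at every step.
- *Two variables.* Loops with two variables already express instances of the target discounted-sum problem (Theorem 6).

We do not settle termination from *all* initial states, which is a different problem.

**Techniques.** Our starting point is the method of Chatterjee, Fu, Goharshady and Goharshady [10] for generating polynomial invariants. They draw assertions from a polynomial template, prove each inductive step by a positivstellensatz identity, and reduce that identity to equations between coefficients.

We use this idea to prove a lower bound. An identity between coefficients remains true when every monomial is replaced by an independent variable. If its multipliers are non-negative constants, the resulting inequality also survives convex combinations. So an invariant with such certificates is inherited by a linear-constraint loop. We design a program whose invariants determine its entire run.

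### 1.1 Related works

| Work | Model | Initial state | Result |
|---|---|---|---|
| [23, 9, 14] | Affine updates over $\mathbb R,\mathbb Q,\mathbb Z$ | all | decidable |
| [12] | Two real variables | all | decidable |
| [4] | Integer loops with two branches, or with an irrational coefficient | all | undecidable |
| [21] | Positivity, up to order five | given | decidable |
| [8] | Octagonal integer loops | given | decidable |
| [4] | Integer loops | precondition | EXPSPACE-hard |
| [1, 2] | Distributional safety | given | Skolem-hard |
| **This paper** | Loops over $\mathbb R,\mathbb Q,\mathbb Z$; distributional safety | given | **undecidable** |

*Table 1. Termination and safety for linear models.*

**Non-convex Models.** Undecidability is known for piecewise-affine maps [15, 19], for controllers that pick among finitely many stochastic matrices [2, 16], and for control sets that are finite unions of affine subspaces [11]. Narendran's theorem on linear equations over $\mathbb N[X]$ [20] can be read as a result about finite runs of integer loops, and it depends on integrality. Our encoding of stacks by real numbers is the standard one from [15, 19].

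**Linearization.** Replacing monomials by variables is the reformulation-linearization technique [22]. Convexifying a union of polyhedra is the basis of disjunctive programming [3]. Certificates that combine products of guards with constant multipliers go back to Handelman [13].

**Comparison with [17, 18].** Monniaux [17] placed configurations on a parabola to prove that the existence of polyhedral invariants is undecidable in the presence of a quadratic guard. He recently obtained the result for linear programs [18]. We borrow the idea of using a parabola. His results concern convex *invariants* of branching programs, whereas our *transition relation* is itself convex.

## 2 Illustrative Example

The following program starts at $y=3/8$, moves to $y=3/2$, and stops.

```
loop
    if   0 <= y <= 1 then y := 4y
    elif 3 <= y <= 4 then y := 4y - 12
    else stop
```

The convex hull of its two branches contains the transitions $0\to0$ and $3\to 0$. It therefore contains $3/8\to0$, and has the spurious infinite run $3/8,0,0,\dots$

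Now add a variable $Y$ that stands for $y^2$. The branches update it linearly, by $Y:=16Y$ and $Y:=16Y-96y+144$. For a branch with interval $[\alpha,\beta]$, we use the guards

$$(y-\alpha)^2\ge0,\qquad (y-\alpha)(\beta-y)\ge0,\qquad(\beta-y)^2\ge0,$$

expanded and with $Y$ in place of $y^2$. These guards are linear, and they imply $\alpha\le y\le\beta$. Take the convex hull again, and start at $(y,Y)=(3/8,9/64)$.

In the original program, $(y-\frac38)^2\le0$ holds initially and $(y-\frac32)^2\le0$ holds after one step. Four identities certify the inductive step and the fact that the program then stops:

1. On the first branch, $16(y-\frac38)^2-(y'-\frac32)^2=0$.
2. On the second branch, $16(y-\frac38)^2-(y'-\frac32)^2=108+96(y-3)$.
3. On the first branch, $(y-\frac32)^2=\frac14+(1-y)+(1-y)^2$.
4. On the second branch, $(y-\frac32)^2=\frac94+3(y-3)+(y-3)^2$.

Each identity only compares coefficients, so it stays true with $Y$ in place of $y^2$. By (1) and (2), every successor of the initial state in the convex hull satisfies $Y-3y+\frac94\le0$. By (3) and (4), every state that has a successor satisfies $Y-3y+\frac94\ge\frac14$. So the convex loop also stops after one step.

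The loop can still mix in the wrong branch. By (2), doing so makes the linearized square negative, and no later step can repair this. The general construction uses the same effect.

## 3 Loops and Machines

### 3.1 Syntax and Semantics

**Loops.** A *loop* with $d$ variables is a rational polyhedron $Q\subseteq\mathbb R^d\times\mathbb R^d$. The guard is included among its inequalities.

**Runs.** A *run* over $\mathbb D\in\{\mathbb R,\mathbb Q,\mathbb Z\}$ is a finite or infinite sequence $X_0,X_1,\dots$ in $\mathbb D^d$ whose consecutive pairs lie in $Q$. The domain is $\mathbb R$ unless stated otherwise. The loop *terminates from* $X_0$ if no infinite run starts there.

**The Termination Problem.** Given $Q$ and a rational point $X_0\in\mathbb D^d$, decide whether $Q$ terminates from $X_0$ over $\mathbb D$.

### 3.2 Sweeping Machines

**Machines.** A *sweeping machine* has states $0,\dots,n-1$ and letters $1,\dots,k$. For each state $q$ and each $a\in\{0,\dots,k\}$, it has at most one rule. A rule has the form $(q,a)\to(q',\omega)$ if $a\ge1$, where $\omega$ is a word. It has the form $(q,0)\to q'$ if $a=0$.

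**Configurations.** A *configuration* is a triple $(q,u,v)$, where $u$ and $v$ are words. Its *head* is $(q,a)$ if $u$ begins with the letter $a$, and $(q,0)$ if $u$ is the empty word $\varepsilon$. The rule for the head is applied as follows:

- a *read rule* takes $(q,au,v)$ to $(q',u,\omega v)$;
- a *turn rule* takes $(q,\varepsilon,v)$ to $(q',v,\varepsilon)$.

A configuration whose head has no rule is *halting*. A *sweep* is a sequence of read steps followed by a turn.

**Lemma 1 (Universality).** *Some sweeping machine has a $\Sigma^0_1$-complete halting problem.*

*Proof.* Fix a universal one-tape Turing machine. Write its configurations as words with end markers, with the state inserted before the scanned cell. A finite transducer with a bounded buffer rewrites such a word into its successor from left to right, adding a blank when necessary. It empties its buffer at the right marker.

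One sweep implements this transducer and leaves the successor word reversed. A second sweep copies the word letter by letter, which restores its order. We omit the rules that read a halting state of the Turing machine. ∎

**Example 1.** Our running example has one state, one letter, and the rules $(0,1)\to(0,11)$ and $(0,0)\to0$. Each sweep doubles the length of the word.

## 4 Undecidability of Termination

### 4.1 Mathematical Tools and Lemmas

**Templates.** We use two parameters $s,r\in[0,1]$ and the template space

$$\mathcal T=\operatorname{span}_{\mathbb R}\{1,s,s^2,r,r^2\}.$$

The *linearization* $\widehat p$ of $p\in\mathcal T$ is the affine function of $(s,S,r,R)$ obtained by replacing $s^2$ with $S$ and $r^2$ with $R$. The map $p\mapsto\widehat p$ is linear.

**Certificates.** The *guards* are the polynomials

$$b_0(s)=(1-s)^2,\qquad b_1(s)=2s(1-s),\qquad b_2(s)=s^2,$$

and the same three polynomials in $r$. A *certificate* for $p\in\mathcal T$ is an identity $p=\sum_i h_i g_i$, where the $g_i$ are guards and the $h_i$ are non-negative constants.

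Let $\Theta\subseteq\mathbb R^4$ be the set on which all six linearized guards are non-negative. It is the product of two copies of the triangle with vertices $(0,0)$, $(\frac12,0)$ and $(1,1)$. It contains $(s,s^2,r,r^2)$ for all $s,r\in[0,1]$.

**Lemma 2 (Certificates).** *If $p$ has a certificate, then $\widehat p\ge0$ on $\Theta$. Moreover, let $\ell$ be an affine function of one of the two parameters.*

1. *If $\ell\ge0$ on $[0,1]$, then $\ell$ and $\ell^2$ have certificates.*
2. *If $|\ell|\ge\delta>0$ on $[0,1]$, then $\ell^2-\delta^2$ has a certificate.*
3. *If $|\ell|\le C$ on $[0,1]$, then $C^2-\ell^2$ has a certificate.*

*Proof.* The first claim follows from $\widehat p=\sum_i h_i\widehat{g_i}$. For the others, put $\ell_0=\ell(0)$ and $\ell_1=\ell(1)$. Then

$$1=b_0+b_1+b_2,\qquad \ell=\ell_0b_0+\tfrac{\ell_0+\ell_1}{2}\,b_1+\ell_1b_2,\qquad \ell^2=\ell_0^2\,b_0+\ell_0\ell_1\,b_1+\ell_1^2\,b_2 .$$

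In each case these identities give non-negative coefficients. For (2), note that $\ell_0$ and $\ell_1$ have the same sign. ∎

### 4.2 Overview of the Approach

Given a sweeping machine $M$, we build a loop $Q_M$ in three steps.

- **Step 1)** Encode each configuration by two numbers $y$ and $z$.
- **Step 2)** Turn each rule into an affine branch. Different branches have well-separated ranges of $y$, and every read branch expands $y$ by a large factor.
- **Step 3)** Add variables for $y^2$ and $z^2$, and take the convex hull of the linearized branches.

Let $\gamma_t$ be the true value of $y$ at time $t$. We then certify that the assertions $(y-\gamma_t)^2\le0$ are inductive during a sweep, with slack on every wrong branch.

### 4.3 The Construction

**Step 1) Encoding configurations.** Put $K=k+1$, $N=nK$ and $B=4N$. For a word $w=w_1\cdots w_m$, let

$$\langle w\rangle=\frac1K\sum_{i=1}^m w_iB^{1-i}.$$

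Since $B\ge K$, we have $kB\le K(B-1)$. Summing the geometric series gives the first of the following facts, and the second is immediate:

$$0\le\langle w\rangle\le1-B^{-|w|},\qquad \langle ww'\rangle=\langle w\rangle+B^{-|w|}\langle w'\rangle. \tag{1}$$

The configuration $c=(q,u,v)$ has the values

$$y(c)=K(q+\langle u\rangle)\in[0,N],\qquad z(c)=\langle v\rangle\in[0,1].$$

Its *encoding* is the rational point

$$[c]=\big(y(c),\,y(c)^2,\,z(c),\,z(c)^2\big).$$

To each pair $e=(q,a)$ we assign the integer $j_e=Kq+a\in\{0,\dots,N-1\}$. Distinct pairs receive distinct integers. If $u=au'$, then $y(c)=j_e+(K/B)\langle u'\rangle$. If $u$ is empty, then $y(c)=j_{(q,0)}$. As $K/B\le\frac14$, every configuration with head $e$ satisfies

$$y(c)\in[\,j_e,\ j_e+\tfrac14\,]. \tag{2}$$

**Step 2) Setting up the branches.** We identify a rule with its left-hand side $e$. Its *branch* consists of four affine functions, each depending on at most one parameter:

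| Rule | $y$ | $z$ | $y'$ | $z'$ |
|---|---|---|---|---|
| $(q,a)\to(q',\omega)$ | $j_e+\frac KB s$ | $r$ | $K(q'+s)$ | $\langle\omega\rangle+B^{-\lvert\omega\rvert}r$ |
| $(q,0)\to q'$ | $j_e$ | $r$ | $K(q'+r)$ | $0$ |

For $s,r\in[0,1]$, these functions satisfy

$$y\in[\,j_e,\ j_e+\tfrac14\,],\qquad y'\in[0,N],\qquad z,z'\in[0,1]. \tag{3}$$

**Example 2.** In the running example, $K=N=2$ and $B=8$. The read branch is $y=1+s/4$, $z=r$, $y'=2s$, $z'=9/16+r/64$. The turn branch is $y=0$, $z=r$, $y'=2r$, $z'=0$. The step $(0,11,\varepsilon)\to(0,1,11)$ takes $(y,z)=(9/8,0)$ to $(1,9/16)$.

**Step 3) Linearizing and taking the convex hull.** The four functions of a branch and their squares lie in $\mathcal T$. Let $Q_e\subseteq\mathbb R^4\times\mathbb R^4$ be the image of $\Theta$ under the affine map

$$\Big(\widehat y,\ \widehat{y^2},\ \widehat z,\ \widehat{z^2}\ ;\ \ \widehat{y'},\ \widehat{y'^2},\ \widehat{z'},\ \widehat{z'^2}\Big).$$

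Define

$$Q_M=\operatorname{conv}\bigcup_e Q_e .$$

This is the convex hull of at most nine rational points per rule. Hence a system of rational inequalities defining it can be computed. By (3) and Lemma 2, $Q_M\subseteq[0,N^2]^8$.

### 4.4 Correctness

**Lemma 3 (True Steps).** *Suppose that rule $e$ takes $c$ to $c'$. Then $([c],X')\in Q_e$ if and only if $X'=[c']$.*

*Proof.* Let $c=(q,u,v)$. Put $r=\langle v\rangle$. Put $s=\langle u'\rangle$ if $u=au'$, and $s=0$ otherwise. By (1), the point $(s,s^2,r,r^2)\in\Theta$ is mapped to $([c],[c'])$.

For uniqueness, the third and fourth coordinates of a point of $Q_e$ are $r$ and $R$. On a read branch, the first coordinate determines $s$, and the second then determines $S$. On a turn branch, $X'$ does not depend on $s$ or $S$. In both cases, the first four coordinates determine $X'$. ∎

**Lemma 4 (Consecution).** *Let $c$ be a configuration with head $e_0$, and put $\gamma=y(c)$.*

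1. *On every branch $e\ne e_0$, the polynomial $(y-\gamma)^2-\frac14$ has a certificate.*
2. *If $e_0$ is a turn rule, then $(y-\gamma)^2=0$ on its branch.*
3. *Suppose that $e_0$ is a read rule taking $c$ to $c'$, and put $\gamma'=y(c')$. Let*
$$D=B^2(y-\gamma)^2-(y'-\gamma')^2.$$
*Then $D=0$ on the branch $e_0$. On every other branch, $D-3N^2$ has a certificate.*

*Proof.* For (1), the bounds (2) and (3) give $|y-\gamma|\ge\frac34\ge\frac12$, so Lemma 2 applies. For (2), both $y$ and $\gamma$ equal $j_{e_0}$.

For (3), let $c=(q,au',v)$ and $s_0=\langle u'\rangle$. On the branch $e_0$, we have $y-\gamma=(K/B)(s-s_0)$ and $y'-\gamma'=K(s-s_0)$. Hence $D=0$.

On any other branch, the equality $B^2/4=4N^2$ gives

$$D-3N^2=B^2\Big((y-\gamma)^2-\tfrac14\Big)+\Big(N^2-(y'-\gamma')^2\Big).$$

The first summand has a certificate by (1). The second has one by Lemma 2, because $y'$ and $\gamma'$ lie in $[0,N]$. ∎

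**Example 3.** For the step in Example 2, $\gamma=9/8$ and $\gamma'=1$. On the turn branch, $D=81-(2r-1)^2=80+2b_1(r)$.

The next lemma shows that a run which survives a sweep has followed it exactly.

**Lemma 5 (Rigidity).** *Let $c_0,c_1,\dots$ be a computation of $M$. Let $h$ be the first index such that $c_h$ is halting or has an empty first word. Suppose that $X_0,\dots,X_{h+1}$ is a run of $Q_M$ with $X_0=[c_0]$. Then $c_h$ is not halting, and $X_t=[c_t]$ for all $t\le h+1$.*

*Proof.* The index $h$ exists because every read step shortens the first word. For $\gamma\in\mathbb R$, define the affine function

$$V_\gamma(X)=X^{(2)}-2\gamma X^{(1)}+\gamma^2,$$

where $X^{(i)}$ is the $i$-th coordinate. If $(X,X')\in Q_e$ is the image of $\theta\in\Theta$, then linearity gives

$$V_\gamma(X)=\widehat{(y-\gamma)^2}(\theta),\qquad V_{\gamma'}(X')=\widehat{(y'-\gamma')^2}(\theta). \tag{4}$$

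Put $\gamma_t=y(c_t)$ and $p_t=V_{\gamma_t}(X_t)$ for $t\le h$. Since $X_0=[c_0]$, we have $p_0=0$.

Each $Q_e$ is convex, so we can write

$$(X_t,X_{t+1})=\sum_e\lambda_{t,e}P_{t,e},\qquad P_{t,e}\in Q_e,\quad\lambda_{t,e}\ge0,\quad\sum_e\lambda_{t,e}=1.$$

Let $w_t$ be the total weight of the rules other than the head of $c_t$.

Apply Lemma 4, Lemma 2 and (4) to each $P_{t,e}$, and average with the weights $\lambda_{t,e}$. Part 3 of Lemma 4 gives

$$p_{t+1}\le B^2p_t-3N^2w_t\qquad(t<h).$$

Parts 1 and 2 give $p_h\ge w_h/4$. Therefore

$$0\le\frac{w_h}{4}\le p_h\le-3N^2\sum_{t<h}B^{2(h-1-t)}w_t\le0 .$$

It follows that $w_t=0$ for every $t\le h$.

If $c_h$ were halting, its head would have no rule and $w_h$ would be $1$. So $c_h$ is not halting. Each pair $(X_t,X_{t+1})$ with $t\le h$ now lies in the polytope of the rule that $M$ applies at time $t$. Lemma 3 and induction on $t$ finish the proof. ∎

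**Theorem 1 (Simulation).** *For every configuration $c$ and every $T\in\mathbb N$, the loop $Q_M$ has a run of $T$ steps from $[c]$ if and only if $M$ makes at least $T$ steps from $c$. If $M$ does not halt, its encoded computation is the only infinite run from $[c]$.*

*Proof.* By Lemma 3, encoded computations are runs.

Suppose that $M$ halts after exactly $H$ steps and that $Q_M$ has a run of $H+1$ steps. Apply Lemma 5 to each complete sweep in turn. The run is then exact at the start of the last, incomplete sweep. One more application contradicts the fact that $c_H$ is halting.

If $M$ does not halt, Lemma 5 applies to every sweep and determines any infinite run completely. ∎

**Theorem 2 (Termination).** *There is a fixed loop with four variables for which termination from a given rational state is undecidable over both $\mathbb R$ and $\mathbb Q$. Over $\mathbb R$, this problem is $\Sigma^0_1$-complete. There is a fixed loop with five variables for which termination from a given integer state is undecidable over $\mathbb Z$.*

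*Proof.* Let $M$ be the machine of Lemma 1. Encoded computations are rational. So by Theorem 1, $Q_M$ terminates from $[c]$ if and only if $M$ halts, over either $\mathbb R$ or $\mathbb Q$.

Since $Q_M$ is compact, a real infinite run exists if and only if runs of every finite length exist. Each finite length can be tested by linear programming. This gives membership in $\Sigma^0_1$.

For the integers, write $Q_M=\{(X,X'):AX+A'X'\le b\}$. Let $\kappa\ge1$ bound the lengths of the words $\omega$ in the rules, and put $C=B^{2\kappa}$. Consider the following loop on $(W,m)\in\mathbb Z^4\times\mathbb Z$:

$$m\ge1,\qquad m'=Cm,\qquad C\,AW+A'W'\le Cm\,b .$$

For $c=(q,u,v)$, start at $m_0=K^2B^{2(|u|+|v|)}$ and $W_0=m_0[c]$.

Any infinite run of this loop yields the infinite run $W_t/m_t$ of $Q_M$. Conversely, suppose that $M$ does not halt. The two words of $c_t$ have total length at most $|u|+|v|+\kappa t$. Hence $W_t=m_0C^t[c_t]$ is integral, and $(W_t,m_0C^t)$ is an infinite run. ∎

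**Remark 1 (Templates Cannot Be Complete).** Non-termination is often proved by a *recurrent set*: a set containing the initial state in which every point has a successor. By Tarski's theorem, the existence of a semi-algebraic recurrent set of any fixed shape is decidable. Non-termination of our fixed loop is not recursively enumerable. So some non-terminating rational state belongs to no semi-algebraic recurrent set at all.

## 5 Extensions and Applications

### 5.1 Reachability

**Theorem 3 (Reachability).** *There is a fixed bounded loop $Q^*$ with four variables such that $(0,0)\in Q^*$ and it is undecidable whether some run from a given rational state reaches the origin. This holds over both $\mathbb R$ and $\mathbb Q$.*

*Proof.* Add two erasing states and an idle state to the machine $M$ of Lemma 1. Renumber the states so that the idle state is $0$.

Every missing rule now leads to the first erasing state. Each erasing state performs one sweep without output. The first passes control to the second, and the second to the idle state. The idle state has the rule $(0,0)\to0$.

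The resulting machine $M^*$ never halts from a configuration of $M$. It reaches $(0,\varepsilon,\varepsilon)$ exactly when $M$ halts, and this is the only configuration encoded by the origin.

Let $Q^*=Q_{M^*}$. Then $(0,0)\in Q^*$, so a run that reaches the origin extends to an infinite run. By Theorem 1, that run is the encoded computation. The converse follows from Lemma 3. ∎

In the next two subsections, $Q\subseteq[0,N^2]^8$ denotes the four-variable loop of Theorem 2. We start from the pair $([c_0],[c_1])$ given by the first step of the machine. Restricting to machine inputs that make at least one step preserves undecidability.

### 5.2 Markov Decision Processes

A strategy may be randomized and may depend on the history. Together with an initial distribution $\mu_0$, it determines the distribution $\mu_t$ of the state at each time $t$.

**Theorem 4 (Distributional Safety).** *The following problems are undecidable, with a rational distribution $\mu_0$ as the only input.*

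1. *For a fixed MDP with ten states and a fixed rational polytope $H$: does some strategy ensure $\mu_t\in H$ for all $t$?*
2. *For a fixed MDP and a fixed set $G$ of states: does some strategy ensure $\mu_t(G)\ge\frac12$ for all $t$?*

*Proof.* (1) For $X\in[0,N^2]^4$, let $\pi(X)$ be the probability vector in $\mathbb R^5$ whose first four entries are $X/(4N^2)$. The map $\pi$ is affine and injective.

The states are $(i,\mathrm{old})$ and $(i,\mathrm{new})$ for $1\le i\le5$. The only action at $(i,\mathrm{new})$ leads to $(i,\mathrm{old})$. At $(i,\mathrm{old})$ there are five actions, one leading to each state $(i',\mathrm{new})$. Listing the old states first, put

$$H=\Big\{\big(\tfrac12\pi(X),\ \tfrac12\pi(X')\big):(X,X')\in Q\Big\}.$$

Let $\mu_0$ be the point of $H$ corresponding to $([c_0],[c_1])$.

Under any strategy, the old half of $\mu_{t+1}$ equals the new half of $\mu_t$. So a safe strategy yields an infinite run of $Q$. Conversely, let $X_0,X_1,\dots$ be an infinite run with this initial pair. At time $t$, choose the action at every old state according to $\pi(X_{t+2})$. This strategy is safe.

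(2) Within the probability simplex, describe $H$ by homogeneous rational inequalities

$$\sum_\sigma\alpha_j(\sigma)\mu(\sigma)\ge0\qquad(1\le j\le J),$$

scaled so that $|\alpha_j(\sigma)|\le1$. The new MDP has states $(\sigma,j,\beta)$, where $\sigma$ is one of the ten states above and $\beta\in\{0,1\}$.

If $j<J$, the next step keeps $\sigma$ and increases $j$. If $j=J$, it applies an action of the first MDP and resets $j$ to $1$. On entering $(\sigma,j)$, the bit $\beta$ is set to $1$ with probability $(1+\alpha_j(\sigma))/2$, using a fresh coin. Initially $j=1$, the component $\sigma$ has the distribution from part (1), and $\beta$ is drawn in the same way.

Let $G$ consist of the states with $\beta=1$. Let $\nu_t$ be the distribution of $\sigma$ during the $t$-th block of $J$ steps, counted from zero. Under any strategy, the probability of $G$ at time $tJ+j-1$ is

$$\frac12+\frac12\sum_\sigma\alpha_j(\sigma)\nu_t(\sigma).$$

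So the threshold holds at all times exactly when every $\nu_t$ lies in $H$. The argument of part (1) applies to the sequence $\nu_t$. ∎

### 5.3 Constrained Linear Systems

**Theorem 5 (Controlled Invariance).** *Each of the following is undecidable for a fixed controllable system $x_{t+1}=Fx_t+Eu_t$ and a fixed rational polytope $P$, with a rational state $x_0$ as the only input.*

1. *With ten states and one input: can the state be kept in $P$ forever?*
2. *With eight states and four inputs: can the state be steered to the origin without leaving $P$?*

*Proof.* (1) Use the shift register $(x^{(1)},\dots,x^{(10)})\mapsto(x^{(2)},\dots,x^{(10)},u)$. For $1\le i\le5$, let $P_i$ be the set of vectors with entries $1$ at positions $i$ and $i+5$, and all other entries in $[0,\frac12]$. In $P_1$, require also that the eight other entries, multiplied by $2N^2$, form a point of $Q$. Let $P=\operatorname{conv}(P_1\cup\dots\cup P_5)$.

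A point of $P$ with entry $1$ at position $i$ or $i+5$ must lie in $P_i$. So a trajectory that starts in $P_1$ and stays in $P$ visits $P_1,P_5,P_4,P_3,P_2,P_1,\dots$ in this order. Its visits to $P_1$ spell out an infinite run of $Q$.

Conversely, an infinite run gives such a trajectory: list the blocks $(1,X_t/(2N^2))$ one after another. Take $x_0$ to consist of the blocks for $[c_0]$ and $[c_1]$.

(2) Use the system $(X,X')\mapsto(X',u)$ on $\mathbb R^4\times\mathbb R^4$ with $P=Q^*$. Start at the encoded first step of $M^*$. Trajectories inside $P$ are runs of $Q^*$, so Theorem 3 applies. ∎

### 5.4 Loops with Two Variables

The *target discounted-sum problem* [7] asks, after normalization, whether a rational $\tau$ can be written as $\sum_{t\ge0}a_t\lambda^t$ with all $a_t\in\{0,1\}$. Here $\lambda\in(0,1)$ is rational. The problem is decidable for $\lambda\ge\frac12$ and when $1/\lambda$ is an integer [7]. To our knowledge, it is open in general, including for $\lambda\le\frac13$.

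**Theorem 6 (Two Variables).** *For every rational $\lambda\in(0,\frac13]$, one can compute a loop with two variables that has an infinite run from $(\tau,\tau^2)$ if and only if $\tau$ has such an expansion.*

*Proof.* Put $L=1/(1-\lambda)$, so that $\lambda L\le\frac12$. For $a\in\{0,1\}$, take the branch $y=a+\lambda Ls$, $y'=Ls$. Linearize as in Step 3, omitting $z$, and take the convex hull. The two ranges of $y$ are $I_0=[0,\lambda L]$ and $I_1=[1,L]$. An expansion of $\tau$ gives an infinite run through its normalized tails.

Conversely, let $X_0,X_1,\dots$ be an infinite run from $(\tau,\tau^2)$. Put $\gamma_0=\tau$. As long as $\gamma_t$ lies in some $I_{a_t}$, put $\gamma_{t+1}=(\gamma_t-a_t)/\lambda\in[0,L]$. If this process never stops, then $\tau=\sum_t a_t\lambda^t$.

Suppose that it stops at time $h$. For $t<h$, on the branch $a$ we have

$$\lambda^{-2}(y-\gamma_t)^2-(y'-\gamma_{t+1})^2=\frac{(a-a_t)^2}{\lambda^2}+\frac{2(a-a_t)}{\lambda}\,(y'-\gamma_{t+1}).$$

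The right side is affine in $s$. It is non-negative on $[0,1]$, because $|y'-\gamma_{t+1}|\le L\le1/(2\lambda)$. By Lemma 2 it has a certificate. As in Lemma 5, we obtain $V_{\gamma_h}(X_h)\le0$.

However, $\gamma_h$ has a distance $\delta>0$ from $I_0\cup I_1$. Since $X_h$ has a successor, Lemma 2 gives $V_{\gamma_h}(X_h)\ge\delta^2$. This is a contradiction. ∎

## 6 Conclusion

Quadratic invariants with constant-multiplier certificates can force a convex transition relation to follow a deterministic computation. This makes termination from a given state undecidable for linear-constraint loops, and settles the corresponding problems for MDPs and constrained linear systems.

Our results leave open the cases of two and three real variables. They do not apply to deterministic affine loops, so the Positivity Problem is unaffected. They also do not decide termination of integer loops from all initial states, because the proof needs an initial state that lies exactly on the lifted parabolas.
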